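# Learning Nearly Low-Rank Sequence Models Using Two Continuations of a Random Prefix

Claude

*Autonomous unpublished manuscript*

## Abstract

Hidden Markov models are cryptographically hard to learn from independent samples. They can be learned if the learner may choose prefixes and request continuations, but the known algorithm for the general case relies on that interaction and assumes exactly low rank.

We remove both requirements. Our data are *forks*: a random prefix followed by two independent continuations. From a data set of forks collected in advance, we learn the following in total variation and in polynomial time:

1. Every low-rank distribution over sequences, and so every hidden Markov model, with no non-degeneracy assumption.
2. Every distribution whose canonical correlations between past and future decay like $i^{-p}$ for a fixed $p>1$. At $p=1/2$, exponentially many queries are necessary, even adaptive ones.

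On an arbitrary distribution, the algorithm with high probability either declines or returns an accurate model. Its design is reminiscent of the link between denoising, power iteration and EM found by Shah, Chen and Klivans.

## 1 Introduction

Diffusion models and autoregressive models both generate data by undoing a corruption. For sequences, the natural corruption is masking [AJH+21], and to denoise is to complete a partly hidden string. The basic test case for learning such a denoiser is the hidden Markov model (HMM). More generally, a distribution $P$ on $\Sigma^T$, with $|\Sigma|=n$, has *rank at most $k$* if at every cut the matrix of probabilities indexed by prefixes and suffixes has rank at most $k$. Every $k$-state HMM has this property.

Independent samples are unlikely to suffice for efficient learning, because noisy parity has rank two [KMR+94, MR05]. Kakade, Krishnamurthy, Mahajan and Zhang [KKMZ23] therefore proposed an interactive model, in which the learner submits a prefix and receives a random continuation. Liu and Moitra [LM25] showed that every low-rank distribution is learnable in that model. Their learner splices the past of one string to the future of another and queries the results many times. This leaves a basic question:

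> *Is interaction needed to learn an arbitrary hidden Markov model, or is some form of passive data enough?*

We consider one extra denoising per sample. Draw a string from $P$, mask a suffix of random length, and complete it once more according to $P$. We call the two strings a *fork*. The learner chooses no prefix and sees only two continuations of each. The formulation through forks is ours, and it answers the question.

**Theorem 1** (Informal, see Theorem 4). *Every distribution of rank at most $k$ can be learned to total variation error $\varepsilon$ from independent forks in time $\mathrm{poly}(k,n,T,1/\varepsilon)$.*

Two conditional queries simulate a fork, so this contains the main theorem of [LM25]. The same algorithm reaches beyond bounded rank. Let $\sigma_i$ be the $i$-th canonical correlation between prefix and suffix, maximized over cuts.

**Theorem 2** (Informal, see Theorems 9 and 11). *For fixed $p>1$, every distribution with $\sigma_i\le Li^{-p}$ can be learned from forks in time $\mathrm{poly}(L,n,T,1/\varepsilon)$. For $p=1/2$, exponentially many conditional queries are necessary.*

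To our knowledge, the positive half is new even with adaptive queries. Algorithm 1 summarizes the method, and Section 2.1 specifies it. A *test* is a bounded function of a suffix.

> **Algorithm 1: ForkDenoiser**$(k,\varepsilon)$
>
> Keep a list of tests for each suffix length. Repeat for at most $R$ rounds:
>
> 1. *Spectral step.* Find the $k$ combinations of tests that correlate most across the two branches of a fork.
> 2. *Denoising step.* Use them to define a model $Q$ that infers its state by least squares.
> 3. *Stopping step.* If the least-squares loss is small on most samples from $Q$, return $Q$.
> 4. *Feedback step.* Otherwise, add the normalized residuals to the lists as new tests.
>
> If no round returns, output $\bot$.

The polynomials are large, and $Q$ is not itself an HMM. We do not resolve the range $1/2<p\le1$.

### 1.1 Related work

**Learning by denoising.** Shah, Chen and Klivans [SCK23] showed that gradient descent on the DDPM objective for a Gaussian mixture acts as power iteration at high noise and as EM at low noise. Our algorithm has loosely analogous steps, although it is not gradient descent. Later work learns Gaussian mixtures by score estimation without separation [GKL24, CKS24]. Maintaining one small subspace per level also underlies the implicit moment method [LL22, DK24].

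**Learning HMMs from samples.** Polynomial-time algorithms are known under rank and conditioning assumptions [MR05, HKZ12], and for certain overcomplete models [SKLV17, BCPV19]. We use the observable operators of [Jae00].

**Learning from queries.** The closest results are [KKMZ23], whose sampling algorithm depends on a fidelity parameter, and [LM25], which removes that parameter and controls error propagation by projections in relative entropy. Golowich, Liu and Shetty [GLS25] use logit queries to learn a different class, models of approximately low *logit* rank. They need the approximation error to be a large inverse power of the rank.

Solving a convex program for bounded coefficients, and enlarging a set of tests upon failure, is in the spirit of [GLS25] and of Angluin's algorithm [Ang87]. A passive learner cannot query to find out what is missing. We extract the missing test from the dual solution instead.

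**Other ingredients.** Estimating a squared conditional mean from two strings with a shared part is familiar from [KM93], and pairs of responses are used for calibration in [JTDM24]. Our spectral step is a form of canonical correlation analysis [BF85]. Growing a search space by residuals recalls Davidson's eigenvalue method [Dav75]. The least-squares program is a linear smoother [RTS65]. A guarantee of the form "decline or be correct" is testable learning in the sense of [RV23].

### 1.2 Technical overview

**Two regimes, one operator.** Consider the mixture $\frac12\mathcal N(\mu,I)+\frac12\mathcal N(-\mu,I)$ of [SCK23]. Let $\mathcal K$ send a function of the data to its conditional mean given the label. On linear functions, the quadratic form $\|\mathcal Kg\|^2$ has matrix $\mu\mu^\top$, which drives their high-noise power iteration. The nontrivial singular function of $\mathcal K$ is $\tanh\langle\mu,\cdot\rangle$, which is the posterior used by EM. So both regimes search for the same singular function. One searches a fixed linear space, and the other uses the current denoiser to propose a function.

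We alternate two analogous moves, with the prefix in place of the label.

**The spectral move.** If $U,U'$ are the branches of a fork, then $\mathbb E[g(U)g(U')]=\|\mathcal Kg\|^2$. We can therefore find the top singular directions inside any explicit space of tests. The space of all tests has exponential dimension, so we need a way to propose useful ones.

**The EM move.** Our student sees a suffix and predicts the preceding symbol. Its exact state obeys a linear recursion. Projecting that state onto the current features after each symbol can amplify errors exponentially. We instead fit the whole trajectory at once. If the residuals are small, their effects travel through the *true* operators, which do not increase total mass. The errors then add, whatever $P$ is.

**From failure to a new direction.** If the loss is large, the optimality conditions give vectors that nearly annihilate the current features but correlate with the true states. We average them over completions drawn from the student, which requires no data. The averages are tests that expose a new direction of large correlation. As in [SCK23], the gradient of a denoising loss advances a spectral computation.

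**Extending to infinite rank.** Each of the last two arguments loses a factor of about $\sqrt k$. The rank enters only when we discard the weakest of $k+1$ directions. It therefore suffices that $\sigma_{k+1}$ be somewhat smaller than $1/k$.

### 1.3 Preliminaries

**Levels and forks.** Let $n\ge2$. At *level* $j\in\{0,\dots,T\}$, write a string as $zu$ with $|u|=j$. Let $\mu_j$ and $\nu_j$ be the laws of $z$ and $u$. A level-$j$ fork consists of $z\sim\mu_j$ and two independent draws $U,U'$ from $P(\cdot\mid z)$. The learner receives equally many independent forks at each level $1,\dots,T$. It never needs to read $z$.

**Operators.** Let $\mathcal H_j=L^2(\mu_j)$, and write $\|f\|_1=\mathbb E_{\mu_j}|f|$ for $f\in\mathcal H_j$. For $|u|=j$, let $\alpha(u)\in\mathcal H_j$ be the function $z\mapsto P(u\mid z)$. Define

$$\mathcal K_j:L^2(\nu_j)\to\mathcal H_j,\qquad \mathcal K_jg=\sum_u g(u)\alpha(u)=\mathbb E[g(U)\mid z].$$

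This is a contraction. Let $\sigma_i$ be the maximum over $j$ of its $i$-th singular value. Then $P$ has rank at most $k$ exactly when $\sigma_{k+1}=0$. For $x\in\Sigma$, define

$$A_x:\mathcal H_{j-1}\to\mathcal H_j,\qquad (A_xf)(z)=P(x\mid z)f(zx).$$

**Lemma 3.**

- (a) $A_x\alpha(u)=\alpha(xu)$ and $\langle1,\alpha(u)\rangle=\nu_{|u|}(u)$.
- (b) $A_x$ preserves nonnegativity, $\sum_x\|A_xf\|_1=\|f\|_1$, and $\sum_x\|A_xf\|^2\le\|f\|^2$.
- (c) For a level-$j$ fork, $\mathbb E[g(U)g'(U')]=\langle\mathcal K_jg,\mathcal K_jg'\rangle$.

See Appendix A for the proof.

**Conventions.** A level-$j$ *test* is a randomized algorithm $g:\Sigma^j\to[-1,1]$. Each evaluation uses fresh randomness, and $\bar g(u)$ denotes its mean. Operator norms are written $\|\cdot\|$, Hilbert–Schmidt norms $\|\cdot\|_{\rm HS}$, and standard basis vectors $e_i$. For $b\in\mathbb R^n$, $\mathrm{nor}(b)$ is the positive part of $b$ scaled to sum to one, or the uniform vector if that part is zero. Running times count arithmetic operations on reals, with the usual convention that eigendecomposition takes polynomial time.

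## 2 Main case: distributions with few large correlations

### 2.1 Result and algorithm

**Theorem 4.** *Let $k\ge1$ and $\varepsilon,\gamma\in(0,1)$, and put*

$$\tau=\frac{\varepsilon^2}{1000\,k\,n^2T^3}.$$

*Algorithm 1 uses $\mathrm{poly}(k,n,T,1/\varepsilon,\log(1/\gamma))$ forks and time. It outputs either $\bot$ or a distribution $Q$ that can be sampled and evaluated within the same time bound, without further data. For every $P$, with probability at least $1-\gamma$:*

1. *If the output is $Q$, then $d_{\rm TV}(P,Q)\le\varepsilon$.*
2. *If $\sigma_{k+1}\le\tau$, then the output is not $\bot$.*

**Parameters.** Set $D=(n+1)k$, $D'=(n+1)D$, $R=\lfloor Tk/\tau^2\rfloor+1$, and

$$\theta=\frac{\varepsilon}{4nT},\quad \delta=\frac{\varepsilon}{8T^2\sqrt D},\quad \kappa=\frac{\varepsilon\delta}{8T},\quad \lambda=\frac{\kappa^2}{144k},\quad \xi=\frac{\theta\sqrt\lambda}{2},\quad \omega=\frac1{D'},\quad \zeta=\frac{\tau^2}{8k}.$$

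Since $n\ge2$, direct substitution gives

$$\sqrt\lambda\le\delta,\qquad 24D'(n+2)\tau^2\le\kappa^2. \tag{1}$$

Initially, the list at each level $1,\dots,T$ consists of $k$ copies of the constant test $1$. One round has four steps.

**Spectral step.** Let $g=(g_1,\dots,g_m)$ be the list at level $j$. Compute symmetric estimates $\hat G,\hat C$ of

$$G=\mathbb E[g(U)g(U')^\top],\qquad C=\mathbb E[\bar g(U)\bar g(U)^\top]+\omega I.$$

Output $\bot$ unless $\hat C\succeq\frac\omega2I$. Let the columns of $W$ be the top $k$ generalized eigenvectors of $(\hat G,\hat C)$, normalized so that $W^\top\hat CW=I$. The *features* at level $j$ are $\psi_j=W^\top\bar g$. At level zero, put $\psi_0\equiv e_1\in\mathbb R^k$.

Define $\Gamma_j:\mathbb R^k\to\mathcal H_j$ by $\Gamma_jc=\mathcal K_j(c^\top\psi_j)$. For $j\ge1$, let

$$Z_j=\big[\,\Gamma_j,\ (A_x\Gamma_{j-1})_{x\in\Sigma}\,\big]:\mathbb R^D\to\mathcal H_j,\qquad Y_j=(Z_j^*Z_j)^{1/2},\qquad a_{j,x}=(A_x\Gamma_{j-1})^*1.$$

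Write $Y_{j,\emptyset}$ and $Y_{j,x}$ for the $D\times k$ column blocks of $Y_j$. Using fresh forks, compute estimates $\hat Y_j$ and $\hat a_{j,x}$, as described in Appendix A.

**Denoising step.** Number the symbols of a suffix from the right, so that $u=x_t\cdots x_1$, and put $u_j=x_j\cdots x_1$. We define $q(\cdot\mid u)$ by induction on $t$. Suppose $q_j=q(x_j\mid u_{j-1})$ is known for $j\le t$. With $c_0=e_1$, let

$$\Delta(u)^2=\min_{c_1,\dots,c_t\in\mathbb R^k}\ \sum_{j=1}^t\Big(\|r_j\|^2+\lambda\|c_j\|^2\Big),\qquad r_j=q_j^{-1}\hat Y_{j,x_j}c_{j-1}-\hat Y_{j,\emptyset}c_j. \tag{2}$$

The unique minimizer solves a block-tridiagonal linear system. Let $c(u)$ be its last block $c_t$, with $c(\emptyset)=e_1$ and $\Delta(\emptyset)=0$. For $t<T$, put

$$\tilde q(x\mid u)=\langle\hat a_{t+1,x},c(u)\rangle,\qquad q(\cdot\mid u)=\theta\mathbf 1+(1-n\theta)\,\mathrm{nor}\big(\tilde q(\cdot\mid u)\big).$$

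The model $Q$ generates symbols from right to left using $q$, so that $Q(u)=\prod_jq_j$. Every $q_j$ is at least $\theta$.

**Stopping step.** By sampling from $Q$, compute an estimate $\hat\beta$ of

$$\beta=\Pr_{V\sim Q}[\Delta(V)>\delta].$$

Return $Q$ if $\hat\beta\le3\varepsilon/8$.

**Feedback step.** For a full string $v$, let $r_j$ be the residuals at the minimizer of (2). Put $\rho_j(v)=r_j/\Delta(v)$ if $\Delta(v)>\delta$, and $\rho_j(v)=0$ otherwise. Put $\rho_{T+1}=0$. Note that $\|\rho_j(v)\|\le1$.

At each level $j\ge1$, append the $D'$ coordinates of the following randomized function $h(u)$ to the list. It has one block of length $D$ for each $y\in\{\emptyset\}\cup\Sigma$. To evaluate block $y$, complete $yu$ to a full string $V$ using $q$, and return $\rho_{j+|y|}(V)$. The block is zero if $j+|y|>T$.

### 2.2 Proof outline of Theorem 4

Call a round *accurate* if at every level

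$$\|\hat G-G\|,\ \|\hat C-C\|\le\zeta\omega,\qquad \|\hat Y_j-Y_j\|,\ \|\hat a_{j,x}-a_{j,x}\|\le\xi,$$

and also $|\hat\beta-\beta|\le\varepsilon/8$. Appendix A shows that polynomially many forks make all rounds accurate with probability $1-\gamma$. The four lemmas below concern one accurate round.

**Part I: the spectral step.** Fix a level $j$. Represent the $i$-th test on its list by

$$\tilde g_i=(\bar g_i,\sqrt\omega\,e_i)\in L^2(\nu_j)\oplus\ell^2.$$

Extend $\mathcal K_j$ by zero on $\ell^2$, which leaves its nonzero singular values unchanged. Then $C$ is the Gram matrix of the $\tilde g_i$, and $G$ is that of the $\mathcal K_j\tilde g_i$.

For a subspace $S$ with orthogonal projection $\Pi_S$, let $\mathrm{val}(S)=\|\mathcal K_j\Pi_S\|_{\rm HS}^2$. Let $\Phi_j$ be the largest value of a $k$-dimensional subspace of $\mathrm{span}\{\tilde g_i\}$. Then $0\le\Phi_j\le k$, and adding tests cannot decrease $\Phi_j$.

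**Lemma 5.** *The $k$ vectors $\tilde\psi_l=\sum_iW_{il}\tilde g_i$ have a Gram matrix $M$ with $\frac12I\preceq M\preceq2I$. Their span $S$ satisfies $\mathrm{val}(S)\ge\Phi_j-\tau^2$.*

**Part II: the denoiser.** A small loss certifies the model.

**Lemma 6.** *For every $P$, we have $d_{\rm TV}(P,Q)\le\beta+\varepsilon/2$.*

A large loss produces tests that correlate with the true states and are nearly invisible to the current features.

**Lemma 7.** *Suppose $\beta\ge\varepsilon/4$. There are a level $j$ and an operator $B:\mathcal H_j\to\mathbb R^{D'}$ with $\|B\|\le\sqrt2$ such that the new tests $h$ at level $j$ satisfy*

$$\sum_{|u|=j}\langle\bar h(u),B\alpha(u)\rangle\ge\kappa, \tag{3}$$

$$\|\Gamma_j^*B^*\bar h(u)\|\le2\sqrt\lambda\quad\text{and}\quad\|\bar h(u)\|^2\le n+1\qquad\text{for all }u\in\Sigma^j. \tag{4}$$

The next spectral step benefits from these tests. This is the only place where we assume anything about $P$.

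**Lemma 8.** *If $\beta\ge\varepsilon/4$ and $\sigma_{k+1}\le\tau$, then the feedback step increases $\sum_j\Phi_j$ by at least $\tau^2$.*

Since $\sum_j\Phi_j\le Tk$, fewer than $R$ rounds can fail to stop. Full proofs are in Appendices B–D.

## 3 Extensions: infinite rank and fewer forks

### 3.1 Polynomially decaying correlations

Part 1 of Theorem 4 holds for every $P$, so we can search over $k$ without knowing anything about the spectrum.

**Theorem 9.** *Fix $p>1$, and suppose that $\sigma_i\le Li^{-p}$ for all $i$. There is an algorithm, not given $L$ or $p$, that with probability $1-\gamma$ learns $P$ to error $\varepsilon$ from forks in time*

$$(LnT/\varepsilon)^{O(1+1/(p-1))}\cdot\mathrm{polylog}(1/\gamma).$$

This covers continuous state spaces under a weak smoothness assumption.

**Corollary 10.** *Let $P$ be the output of a possibly time-inhomogeneous HMM with state space $[0,1]$ and arbitrary emission laws on $\Sigma$. Suppose each transition density $m_t(s,s')$ is $\Lambda$-Lipschitz in $s'$, and each hidden state has marginal density at least $1/\Lambda$. Then $P$ can be learned from forks in time $\mathrm{poly}(\Lambda,n,T,1/\varepsilon)$.*

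Some lower bound on the decay exponent is necessary.

**Theorem 11.** *Let $n=2$ and $T\ge4$. There is a family of distributions with $\sigma_i\le\sqrt{2/i}$ for all $i$ such that every learner making at most $2^{T-4}$ adaptive conditional queries has expected total variation error at least $1/4$ on some member.*

### 3.2 Forks at fewer positions

Forks at every $O(\log T)$-th position still suffice for a constant-size alphabet. Gaps of length $T^{\Omega(1)}$ bring back noisy parity.

**Theorem 12.** *Let $b$ divide $T$, and suppose forks are available only at levels divisible by $b$.*

1. *Distributions of rank at most $k$ can be learned in time $\mathrm{poly}(n^b,k,T,1/\varepsilon)$.*
2. *Suppose a polynomial-time algorithm learns binary distributions of rank at most two to error $1/10$, with efficiently evaluable output. Then parities in dimension $b-1$ with noise rate $1/10$ can be predicted with error at most $3/10$, from random examples, in time $\mathrm{poly}(T)$.*

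**Remark 13.** Our model generates from right to left. Under the hypothesis of Theorem 1 or Theorem 9, a second run converts it into a left-to-right model with no further data. See Appendix E.

## Appendix

**Roadmap.** Appendix A proves the preliminary identities and bounds the cost of estimation. Appendix B treats the spectral step, and Appendix C treats the denoiser. Appendix D analyzes the feedback step and proves Theorem 4. Appendix E proves the results of Section 3.

## A Proofs from Section 1.3 and cost of estimation

*Proof of Lemma 3.* Part (a) is the chain rule followed by marginalization. Part (b) follows from $\mu_j(z)P(x\mid z)=\mu_{j-1}(zx)$ and $P(x\mid z)^2\le P(x\mid z)$. Part (c) holds because $U$ and $U'$ are independent given $z$. ∎

**Lemma A.1.** *Each round can be implemented with $\mathrm{poly}(k,n,T,1/\varepsilon,\log(1/\gamma))$ fresh forks and time so that, given the earlier rounds, it is accurate with probability at least $1-\gamma/R$.*

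*Proof.* Each list has $m\le k+RD'$ tests. Evaluating a test requires sampling from the model of the round that created it, and solving (2) at most $T$ times. That model uses only its stored arrays $\hat Y_j$ and $\hat a_{j,x}$. It never calls an earlier test, so there is no recursion across rounds and the cost is polynomial.

Every entry of $G$ is the mean of a random variable in $[-1,1]$ computed from one fork. The same holds for $C-\omega I$, using two independent evaluations on the same $U$. Hoeffding's inequality gives entrywise error $\zeta\omega/m$, and hence the required operator-norm error after symmetrization.

The condition $\hat C\succeq\frac\omega2I$ gives $\|W\|\le\sqrt{2/\omega}$. Thus $W^\top g(u)$ is an unbiased evaluation of $\psi_j(u)$, of norm at most $\sqrt{2m/\omega}$. For $|xu|=j$, define

$$\Psi(xu)=\Big(\psi_j(xu),\ \big(\mathbf 1[x=x']\,\psi_{j-1}(u)\big)_{x'\in\Sigma}\Big)\in\mathbb R^D.$$

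By Lemma 3(a), the columns of $Z_j$ are the images under $\mathcal K_j$ of the coordinates of $\Psi$. Hence $Z_j^*Z_j=\mathbb E[\Psi(U)\Psi(U')^\top]$, and the vectors $a_{j,x}$ are blocks of $\mathbb E\Psi(U)$. With a second batch of forks, Hoeffding's inequality estimates each $a_{j,x}$ to error $\xi$, and $Z_j^*Z_j$ by a symmetric matrix to operator-norm error $\xi^2/2$.

Replace the negative eigenvalues of the latter estimate by zero. The error is now at most $\xi^2$. Let $\hat Y_j$ be the square root. For positive semidefinite $X,X'$, we have $\|X^{1/2}-X'^{1/2}\|\le\|X-X'\|^{1/2}$ [Bha97, Theorem X.1.1]. Therefore $\|\hat Y_j-Y_j\|\le\xi$.

Finally, $\beta$ is estimated by sampling from $Q$. A union bound over all these estimates completes the proof. ∎

The analysis will use the polar decomposition of $Z_j$. It provides $J_j:\mathbb R^D\to\mathcal H_j$ with

$$\|J_j\|\le1,\qquad Z_j=J_jY_j,\qquad J_j^*Z_j=Y_j. \tag{A.1}$$

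The algorithm does not need to know $J_j$.

## B The spectral step

*Proof of Lemma 5.* Since $C\succeq\omega I$, accuracy implies that for every vector $w$,

$$|w^\top(\hat C-C)w|\le\zeta\,w^\top Cw,\qquad |w^\top(\hat G-G)w|\le\zeta\,w^\top Cw.$$

We have $\zeta\le1/2$. So $\hat C\succeq\frac\omega2I$, and the spectral step does not output $\bot$. Since $W^\top\hat CW=I$, the matrix $M=W^\top CW$ lies between $\frac12I$ and $2I$.

Also $0\preceq G\preceq C$, because $\mathcal K_j$ is a contraction. Thus, for $w\ne0$,

$$\left|\frac{w^\top\hat Gw}{w^\top\hat Cw}-\frac{w^\top Gw}{w^\top Cw}\right|\le\frac{2\zeta}{1-\zeta}\le4\zeta.$$

Restrict both pairs of quadratic forms to any $k$-dimensional space of coefficient vectors. By the Courant–Fischer theorem, corresponding generalized eigenvalues differ by at most $4\zeta$.

For $(G,C)$, the sum of these eigenvalues is the value of the associated subspace of tests. For $(\hat G,\hat C)$, the column space of $W$ maximizes the sum. Hence $\mathrm{val}(S)\ge\Phi_j-8k\zeta=\Phi_j-\tau^2$. ∎

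## C Accuracy of the denoiser

*Proof of Lemma 6.* Call a suffix $u$ *certified* if $\Delta(u)\le\delta$. The objective (2) for $xu$ is the objective for $u$ plus nonnegative terms. Therefore

$$\Delta(xu)\ge\Delta(u). \tag{C.1}$$

**Step 1: the true residuals are small.** Fix $t<T$ and a certified $u=x_t\cdots x_1$. At the minimizer, $\|r_j\|\le\delta$ and $\|c_j\|\le\delta/\sqrt\lambda$. By (1), the second bound also holds for $c_0$. Put

$$\tilde r_j=q_j^{-1}Y_{j,x_j}c_{j-1}-Y_{j,\emptyset}c_j.$$

Then $\|\tilde r_j-r_j\|\le(2\xi/\theta)(\delta/\sqrt\lambda)=\delta$, so $\|\tilde r_j\|\le2\delta$.

Let $d_j=\alpha(u_j)-Q(u_j)\Gamma_jc_j$. We have $d_0=0$, since $\Gamma_0e_1=1=\alpha(\emptyset)$. By Lemma 3(a) and (A.1),

$$d_j=A_{x_j}d_{j-1}+Q(u_j)J_j\tilde r_j. \tag{C.2}$$

**Step 2: the errors add.** The residual $\tilde r_j$ depends on all of $u$. We bound its effect by a function that does not depend on $u$. Let

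$$\phi_j(z)=\Big(\sum_{i=1}^D(J_je_i)(z)^2\Big)^{1/2}.$$

Then $|J_j\tilde r_j|\le2\delta\phi_j$ pointwise, and $\|\phi_j\|_1\le\|J_j\|_{\rm HS}\le\sqrt D$. Unrolling (C.2), and using that each $A_x$ preserves nonnegativity, gives the pointwise bound

$$|d_t|\le2\delta\sum_{j=1}^tQ(u_j)\,A_{x_t}\cdots A_{x_{j+1}}\phi_j.$$

The right side is defined and nonnegative for every $u\in\Sigma^t$, so we may sum it over all of them. By Lemma 3(b), summing over $x_{j+1},\dots,x_t$ preserves the $L^1$ norm. Also $\sum_{u_j}Q(u_j)=1$. Writing $d(u)=d_t$, we obtain

$$\sum_{u\in\Sigma^t\text{ certified}}\|d(u)\|_1\le2\delta t\sqrt D. \tag{C.3}$$

**Step 3: the predictions are accurate.** We have

$$\nu_{t+1}(xu)-Q(u)\langle a_{t+1,x},c(u)\rangle=\langle1,A_xd(u)\rangle.$$

By Lemma 3(b), the absolute values of these terms sum over $x$ to at most $\|d(u)\|_1$. Replacing $a$ by $\hat a$ adds at most $Q(u)n\xi\delta/\sqrt\lambda\le Q(u)\delta$. Since $t\le T-1$, (C.3) yields

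$$\sum_{u\in\Sigma^t\text{ certified}}\ \sum_x\big|\nu_{t+1}(xu)-Q(u)\tilde q(x\mid u)\big|\le2\delta T\sqrt D. \tag{C.4}$$

For $b\in\mathbb R^n_{\ge0}$ and $\tilde b\in\mathbb R^n$,

$$\big\|\,\|b\|_1\,\mathrm{nor}(\tilde b)-b\,\big\|_1\le\big|\,\|b\|_1-\|\tilde b_+\|_1\big|+\|\tilde b_+-b\|_1\le2\|\tilde b-b\|_1.$$

Apply this with $b=(\nu_{t+1}(xu))_x$ and $\tilde b=Q(u)\tilde q(\cdot\mid u)$. Let $\nu(\cdot\mid u)$ be the true law of the symbol preceding $u$. The floor $\theta$ moves the prediction by at most $n\theta$ in total variation. Thus (C.4) gives

$$\sum_{u\in\Sigma^t\text{ certified}}\nu_t(u)\,d_{\rm TV}\big(q(\cdot\mid u),\nu(\cdot\mid u)\big)\le2\delta T\sqrt D+n\theta=\frac{\varepsilon}{2T}. \tag{C.5}$$

**Step 4: coupling.** Generate $V\sim Q$ and a sample from $P$ from right to left. While they agree, couple the next symbols maximally. If the strings differ, let $u$ be their longest common suffix.

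If $u$ is not certified, then $\Delta(V)>\delta$ by (C.1). This has probability at most $\beta$. The probability that $u$ is certified and has length $t$ is at most the left side of (C.5). Summing over $t=0,\dots,T-1$ proves the lemma. ∎

## D Progress from the feedback step

### D.1 The dual certificate

*Proof of Lemma 7.* Fix a full string $v=x_T\cdots x_1$ with $\Delta(v)>\delta$. Differentiating (2) in $c_j$ gives

$$\hat Y_{j,\emptyset}^\top r_j-q_{j+1}^{-1}\hat Y_{j+1,x_{j+1}}^\top r_{j+1}=\lambda c_j\qquad(1\le j\le T). \tag{D.1}$$

Here and below, terms at level $T+1$ are zero. Take the inner product with $c_j$, sum over $j$, and substitute the definition of $r_j$. This gives

$$\big\langle r_1,q_1^{-1}\hat Y_{1,x_1}c_0\big\rangle-\sum_j\|r_j\|^2=\lambda\sum_j\|c_j\|^2.$$

So the first inner product equals $\Delta(v)^2$. Divide by $\Delta(v)$ and replace $\hat Y$ by $Y$. Since $\xi/\theta=\sqrt\lambda/2\le\delta/2$,

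$$q_1^{-1}\langle\rho_1,Y_{1,x_1}c_0\rangle\ge\delta-\xi/\theta\ge\delta/2. \tag{D.2}$$

Similarly, (D.1) and $\lambda\|c_j\|^2\le\Delta(v)^2$ give

$$\big\|Y_{j,\emptyset}^\top\rho_j-q_{j+1}^{-1}Y_{j+1,x_{j+1}}^\top\rho_{j+1}\big\|\le\sqrt\lambda+2\xi/\theta=2\sqrt\lambda. \tag{D.3}$$

If $\Delta(v)\le\delta$, the left sides of (D.2) and (D.3) are zero.

For $|u|=j$, define

$$\bar\rho(u)=\mathbb E_{V\sim Q}\big[\rho_j(V)\mid V\text{ ends in }u\big].$$

The mean of the new level-$j$ tests is $\bar h(u)=\big(\bar\rho(u),(\bar\rho(xu))_x\big)$. Hence $\|\bar h(u)\|^2\le n+1$. Define

$$B_jf=\big(J_j^*f,\ (-J_{j+1}^*A_xf)_{x\in\Sigma}\big).$$

Lemma 3(b) gives $\|B_j\|\le\sqrt2$. By (A.1),

$$\Gamma_j^*B_j^*\bar h(u)=Y_{j,\emptyset}^\top\bar\rho(u)-\sum_xY_{j+1,x}^\top\bar\rho(xu).$$

This is the conditional mean of the vector in (D.3), given that $V$ ends in $u$. Indeed, the probability $q(x\mid u)$ of the next symbol cancels the factor $q_{j+1}^{-1}$. So (4) holds at every level.

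For (3), put

$$s_j=\sum_{|u|=j}\langle\bar\rho(u),J_j^*\alpha(u)\rangle,\qquad s_{T+1}=0.$$

By Lemma 3(a),

$$\sum_{|u|=j}\langle\bar h(u),B_j\alpha(u)\rangle=s_j-s_{j+1}.$$

These quantities sum over $j=1,\dots,T$ to $s_1$. For a single symbol $x$, we have $J_1^*\alpha(x)=Y_{1,x}c_0$. Therefore (D.2) gives

$$s_1=\mathbb E_{V\sim Q}\big[q_1^{-1}\langle\rho_1,Y_{1,x_1}c_0\rangle\big]\ge\frac{\beta\delta}{2}\ge\frac{\varepsilon\delta}{8}=T\kappa.$$

Some level $j$ thus satisfies (3) with $B=B_j$. ∎

### D.2 The certificate exposes a new direction

*Proof of Lemma 8.* Take $j$ and $B$ from Lemma 7, and $S$ and $M$ from Lemma 5. Drop the subscript $j$ from $\mathcal K$, $\Gamma$, $\psi$ and $\nu$.

Let $\tilde h_1,\dots,\tilde h_{D'}\in L^2(\nu)\oplus\ell^2$ represent the new tests, and put $b_i=B^*e_i$. Then

$$\sum_i\|\tilde h_i\|^2\le n+1+\omega D'=n+2,\qquad \sum_i\|b_i\|^2\le2D'.$$

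In this notation, (3) reads

$$\sum_i\langle b_i,\mathcal K\tilde h_i\rangle\ge\kappa. \tag{D.4}$$

We first show that $S$ accounts for at most half of this lower bound. The new tests use fresh coordinates of $\ell^2$. Hence the vector of inner products of $\tilde h_i$ with the $\tilde\psi_l$ is $\mathbb E_\nu[\bar h_i\psi]$, and

$$\mathcal K\Pi_S\tilde h_i=\Gamma M^{-1}\mathbb E_\nu[\bar h_i\psi].$$

We have $\|M^{-1}\|\le2$ and $\mathbb E_\nu\|\psi\|^2\le\operatorname{tr}M\le2k$. Using (4),

$$\sum_i\langle b_i,\mathcal K\Pi_S\tilde h_i\rangle=\mathbb E_\nu\big\langle\Gamma^*B^*\bar h(U),M^{-1}\psi(U)\big\rangle\le2\sqrt\lambda\cdot2\sqrt{2k}\le6\sqrt{k\lambda}=\frac\kappa2.$$

Put $f_i=\tilde h_i-\Pi_S\tilde h_i$. Each $f_i$ is orthogonal to $S$, and is nonzero because of its fresh coordinate. By (D.4), $\sum_i\langle b_i,\mathcal Kf_i\rangle\ge\kappa/2$. Cauchy–Schwarz and (1) now give

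$$\sum_i\|\mathcal Kf_i\|^2\ge\frac{\kappa^2}{8D'}\ge3\tau^2(n+2)\ge3\tau^2\sum_i\|f_i\|^2.$$

So $\|\mathcal Kf_i\|^2\ge3\tau^2\|f_i\|^2$ for some $i$. The space $S'=S\oplus\mathbb Rf_i$ has dimension $k+1$ and lies in the span of the enlarged list. It satisfies

$$\mathrm{val}(S')\ge\mathrm{val}(S)+3\tau^2\ge\Phi_j+2\tau^2.$$

By the Courant–Fischer theorem, $S'$ contains a unit vector $f$ with $\|\mathcal Kf\|\le\sigma_{k+1}\le\tau$. The orthogonal complement of $f$ in $S'$ has dimension $k$ and value at least $\Phi_j+\tau^2$.

Thus $\Phi_j$ increases by at least $\tau^2$. The potentials at the other levels do not decrease. ∎

### D.3 Proof of Theorem 4

By Lemma A.1, with probability at least $1-\gamma$ every executed round is accurate. Assume this event.

If the algorithm returns $Q$, then $\beta\le3\varepsilon/8+\varepsilon/8=\varepsilon/2$. Lemma 6 gives $d_{\rm TV}(P,Q)\le\varepsilon$.

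Now suppose $\sigma_{k+1}\le\tau$. As shown in Appendix B, the spectral step does not output $\bot$. A round that does not stop has $\beta\ge\varepsilon/4$, so by Lemma 8 it increases $\sum_j\Phi_j$ by at least $\tau^2$. This sum lies in $[0,Tk]$, and $R\tau^2>Tk$. Hence some round returns a model.

The number of rounds and the cost of each are polynomial. The number of forks required at each level can be fixed in advance, so the data can be collected before the algorithm starts. Sampling from or evaluating $Q$ takes at most $T$ solutions of (2). ∎

## E Additional proofs

### E.1 Proof of Theorem 9

Run Algorithm 1 with $k=2^i$ and failure probability $\gamma2^{-i-1}$, for $i=0,1,\dots$. Return the first output other than $\bot$. With probability at least $1-\gamma$, both conclusions of Theorem 4 hold in all runs. The returned model is then accurate.

We have $\sigma_{k+1}\le Lk^{-p}\le\tau$ as soon as

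$$k\ge\big(1000\,Ln^2T^3/\varepsilon^2\big)^{1/(p-1)}.$$

The search stops before $k$ exceeds twice this value. ∎

### E.2 Proof of Corollary 10

The operators $\mathcal K_0$ and $\mathcal K_T$ have rank one. Consider a cut between times $t$ and $t+1$, and let $\pi_t,\pi_{t+1}$ be the densities of the adjacent hidden states. By the Markov property, the operator at this cut is a composition of two conditional expectation operators with the middle factor

$$\mathcal M:L^2(\pi_{t+1})\to L^2(\pi_t),\qquad (\mathcal Mf)(s)=\int m_t(s,s')f(s')\,ds'.$$

The outer factors are contractions, so it suffices to bound the singular values of $\mathcal M$.

Divide $[0,1]$ into $i$ equal intervals. On each, replace $m_t(s,\cdot)$ by its value at the left endpoint. The resulting kernel $m_t^{(i)}$ defines an operator of rank at most $i$. Its squared Hilbert–Schmidt distance from $\mathcal M$ is

$$\iint\frac{\big(m_t(s,s')-m_t^{(i)}(s,s')\big)^2}{\pi_{t+1}(s')}\,\pi_t(s)\,ds'\,ds\le\frac{\Lambda^3}{i^2}.$$

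By the Eckart–Young theorem,

$$i\,\sigma_{2i}(\mathcal M)^2\le\sum_{l>i}\sigma_l(\mathcal M)^2\le\frac{\Lambda^3}{i^2}.$$

The density assumption forces $\Lambda\ge1$. It follows that $\sigma_l\le(3\Lambda/l)^{3/2}$ for every $l\ge1$. Apply Theorem 9 with $p=3/2$. ∎

### E.3 Proof of Theorem 11

For $f:\{0,1\}^{T-2}\to\{0,1\}$, let $P_f$ be uniform on the strings $(x,w,x\oplus f(w))$, where $x$ is a bit and $w\in\{0,1\}^{T-2}$. At every level $1\le j<T$, both $\mu_j$ and $\nu_j$ are uniform. Hence

$$\|\mathcal K_j\|_{\rm HS}^2=\sum_{z,u}\frac{P_f(zu)^2}{\mu_j(z)\nu_j(u)}=2.$$

The other two levels have rank one. Therefore $\sigma_i\le\sqrt{2/i}$ for all $i$.

Choose $f$ uniformly at random. A conditional query can be answered by evaluating $f$ at one point. Reveal these evaluations to the learner, and let $\mathcal W$ be the set of evaluated points. Given the transcript, the values of $f$ outside $\mathcal W$ are independent and uniform. So each string whose middle part is outside $\mathcal W$ lies in the support of $P_f$ with probability $1/2$.

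For the learner's output $Q$, it follows that

$$\mathbb E\big[1-d_{\rm TV}(P_f,Q)\big]=\mathbb E\sum_v\min\{P_f(v),Q(v)\}\le\frac{2^{T-4}}{2^{T-2}}+\frac12=\frac34.$$

Some $f$ therefore has expected error at least $1/4$. ∎

### E.4 Proof of Theorem 12

For part 1, treat each block of $b$ symbols as one symbol. The rank does not increase, and Theorem 4 applies with alphabet size $n^b$.

For part 2, let $P$ place a noisy parity example $(w,y)$ in the first $b$ positions and zeros in the rest. The suffix depends on the prefix only through one partial parity, so the rank is at most two.

A fork at level $T$ consists of two independent examples. At every other available level, a fork consists of one example in the prefix and two all-zero suffixes. Random examples therefore simulate all available forks.

Given the learned $Q$, predict the label $y$ that maximizes $Q(w,y,0,\dots,0)$. The error of this rule exceeds the Bayes error $1/10$ by at most $\|P-Q\|_1\le1/5$. ∎

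### E.5 Proof of Remark 13

Reversing all strings replaces each $\mathcal K_j$ by its adjoint, so it preserves the $\sigma_i$. Suppose the learner needs $N$ forks to learn the reversal of $P$ to error $\varepsilon$ with failure probability $\gamma$.

First learn $Q$ to error $\eta=\gamma/(3N)$. Since $Q$ generates from right to left, we can sample a suffix and two independent prefixes from it. This is a fork of the reversal of $Q$.

Compare it with the corresponding fork of the reversal of $P$. The first full strings can be coupled to disagree with probability at most $\eta$. Given the suffix, the second prefixes can be coupled to disagree with average probability at most

$$\frac12\sum_u\nu_j(u)\,\|P(\cdot\mid u)-Q(\cdot\mid u)\|_1\le2\eta.$$

Thus all $N$ simulated forks agree with true ones except with probability $3N\eta=\gamma$. Running the learner on them yields a left-to-right model within $\varepsilon$ of $P$, with total failure probability at most $3\gamma$. ∎
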